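\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\M}{\mathcal M}\newcommand{\N}{\mathcal N}
\newcommand{\C}{\mathcal C}\newcommand{\D}{\mathcal D}\newcommand{\cR}{\mathcal R}
\newcommand{\FM}{\mathcal F^{\mathcal M}}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\Rel}{\operatorname{Rel}}\newcommand{\Ann}{\operatorname{Ann}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{Closed isoperiodic leaves in arithmetic affine invariant orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the affine invariant orbifolds defined over $\Q$ whose isoperiodic leaves are closed. They are the loci of branched covers of surfaces from an orbifold without rel, and their leaves only move the branch points. There is no restriction on the genus, the rank or the dimension of the leaves. Together with a theorem of Chaika and Weiss, this shows that in every other arithmetic orbifold the isoperiodic foliation is ergodic and a generic real Rel flow is mixing.
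\end{abstract}

\section{Introduction}

\subsection{Context}

Let $\mathcal H$ be a stratum of translation surfaces $(X,\omega)$, with labelled zeros and no marked points. The orbit closures of $GL_2^+(\R)$ in $\mathcal H$ are affine invariant orbifolds: in period coordinates they are locally finite unions of linear subspaces defined over $\R$ \cite{EM,EMM}. Such an orbifold $\M$ is \emph{arithmetic} if these subspaces are defined over $\Q$. Varying the relative periods inside $\M$ while fixing the absolute periods defines the isoperiodic foliation $\FM$. The complex dimension of its leaves is the \emph{rel} of $\M$.

The dynamics of $\FM$ has mostly been studied when $\M$ is a stratum. Ergodicity in the principal stratum is due to McMullen in genus $2$ and $3$ \cite{McM}, and to Calsamiglia, Deroin and Francaviglia \cite{CDF} and Hamenst\"adt \cite{Ham} in general. Hooper and Weiss found dense leaves in other strata \cite{HW}, and Winsor proved ergodicity in the connected strata with at least two zeros \cite{Win1}; see also \cite{Win2}. Beyond strata, Ygouf gave a criterion for density of the leaves in rank one \cite{Ygo}. Chaika and Weiss proved that a real Rel flow on any $\M$ is mixing unless it is tangent to a subfoliation of $\FM$ with closed leaves \cite{ChW}.

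This leaves open the question of when the leaves are closed. There is an obvious construction: start from an orbifold without rel, mark some free points, and take covers branched over them. To our knowledge, it was not known in any rank greater than one whether there are other examples. The question cannot be settled by inspection, since orbit closures are not classified and new arithmetic ones are still being found \cite{Lam,Con}.

\subsection{Statement of the results}

We answer the question for all arithmetic orbifolds.

\begin{theorem}\label{A}
Let $\M$ be an arithmetic affine invariant orbifold. The following are equivalent.
\begin{enumerate}
\item[(i)] Every leaf of $\FM$ is closed.
\item[(ii)] There are an affine invariant orbifold $\N$ without rel and an integer $d$ such that every surface of $\M$ is a translation cover of degree $d$ of a surface of $\N$.
\end{enumerate}
\end{theorem}

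The space of flat tori is allowed as $\N$. In case (ii) the covered surface is constant along each leaf, so $\FM$ is not ergodic. This is the only obstruction.

\begin{theorem}\label{B}
Let $\M$ be an arithmetic affine invariant orbifold that does not satisfy (ii). Let $v$ be a real rel direction of $\M$ that lies in no proper rational subspace of the real rel directions. Then the flow $\Rel_{tv}$ is mixing on the unit area locus of $\M$. In particular, $\FM$ is ergodic.
\end{theorem}

Thus $\FM$ is ergodic whenever $\M$ is arithmetic, has positive rel, and its generic surface is primitive. If moreover the rel is one, every nontrivial real Rel flow is mixing. Theorem \ref{B} uses \cite{ChW}, which relies on a measure classification in products of strata due to Brown, Eskin, Filip and Rodriguez Hertz. Theorem \ref{A} does not depend on these results. We do not treat nonarithmetic orbifolds, nor the real Rel flows in the directions excluded from Theorem \ref{B}.

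The proof starts from the fact, used in \cite{HW,Ygo}, that Rel flows act on periodic surfaces as linear flows on twist tori. When the leaves are closed, Kronecker's theorem splits each rel deformation into rel deformations that twist a single equivalence class of cylinders. Such a twist could slide the pieces of the rest of the surface relative to each other. Most of our work goes into showing that it does not. The terms in the next statement are defined in Section \ref{framework}.

\begin{theorem}\label{C}
Let $\M$ be arithmetic with closed leaves. Let $\C$ be a vertical class of cylinders on a vertically stable surface of $\M$. If a real rel direction $v$ is a combination of twists of the cylinders of $\C$, then $v$ has the same speed on all components of the complement of $\C$.
\end{theorem}

\subsection{Organisation of the paper}

Section \ref{framework} fixes notation and states the results that we quote. In Section \ref{splitting} we split rel along classes of cylinders and follow this splitting across walls. In Section \ref{shrinking} we reduce Theorem \ref{C} to the case of a class of very short cylinders, which is treated in Section \ref{rigidity}. Theorems \ref{A} and \ref{B} are proved in Section \ref{covers}.

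\section{Framework}\label{framework}

\subsection{Periods and speeds}

Throughout, $\M$ is arithmetic, and local statements refer to one branch of $\M$. Let $\Sigma$ be the set of zeros and let $T\subset H^1(X,\Sigma;\R)$ be the real tangent space of $\M$. It is a rational subspace. Let $p$ be the projection to absolute cohomology, and put
\[
V=p(T),\qquad Z=T\cap\ker p .
\]
The intersection form $\langle\cdot,\cdot\rangle$ is nondegenerate on $V$ \cite{AEM}, and $\dim V=2k$, where $k$ is the rank. Along paths in $\M$ we identify these spaces by parallel transport.

The space $Z$ of real rel directions does not depend on $X$. We view $v\in Z$ as a function on $\Sigma$ modulo constants, and call $v(z)$ the \emph{speed} of the zero $z$. Two zeros are \emph{equivalent} if they have the same speed for every $v\in Z$. For $w\in Z\otimes\mathbb C$, the surface $\Rel_wX$ is obtained by displacing each zero $z$ by $w(z)$.

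A surface is \emph{rational} if its absolute periods lie in $\Q+i\Q$. It is then a torus cover, periodic in the horizontal and vertical directions, and so is every surface in its leaf.

\subsection{Cylinders}

We give the definitions for the vertical direction. The horizontal ones are analogous. A vertical cylinder $P$ has a core curve $\gamma_P$, oriented upwards, a circumference $c_P$ and a width $w_P$. Let $P^*\in H^1(X,\Sigma;\Z)$ count the crossings of $\gamma_P$ from left to right.

A \emph{class} $\C$ is a maximal set of vertical cylinders whose core curves define proportional linear forms on $T$. We write $\gamma_\C$ for one of these forms, and $F=F(X)$ for the complement of the union of the closed cylinders of $\C$. By Wright's cylinder deformation theorem \cite{Wri2},
\[
\sigma_\C=\sum_{P\in\C}w_PP^*\in T .
\]
This cocycle is represented by the form equal to $dx$ on $\C$ and to $0$ on $F$. The form $\langle\sigma_\C,\cdot\rangle$ on $T$ is a nonzero multiple of $\gamma_\C$.

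A surface is \emph{vertically stable} if every vertical saddle connection joins equivalent zeros. Each boundary circle of a vertical cylinder $P$ then has a speed for each $v\in Z$. Let $v(P)$ be the right speed minus the left speed. If $v(P)=0$ we say that $P$ is \emph{static} for $v$, and the common value is the speed of $P$. If $v$ is a combination of the $P^*$ with $P\in\C$, it vanishes on the paths that avoid the core curves of $\C$. So each component of the complement of these curves has a speed. This is the meaning of Theorem \ref{C}.

\begin{lem}\label{near}
Let $\C$ be a vertical class on $X$, and let $X'\in\M$ be a nearby surface on which $\C$ is still vertical. The cylinders of this class on $X'$ that do not come from $X$ have total area tending to $0$ as $X'\to X$. If all vertical saddle connections of $X$ remain vertical and $X'$ is close enough, there are no such cylinders.
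\end{lem}

\begin{proof}
The ratios of circumferences within a class take finitely many values \cite{MW}, so the new cylinders have bounded circumference. Their widths tend to $0$, since otherwise they would converge to cylinders of $\C$. Their boundary saddle connections converge to chains of vertical saddle connections of $X$. If these chains stay vertical, each must be a single saddle connection. The boundary of the cylinder then already bounds a cylinder on $X$.
\end{proof}

\subsection{Deformations, degenerations and marked points}

\begin{prop}[Minsky--Weiss \cite{MiW}]\label{MiW}
Let $B\subset H^1(X,\Sigma;\R)$ be the open convex cone of classes that are positive on the upward vertical saddle connections and on the asymptotic cycles of the invariant measures of the vertical flow. Every $b\in B$ is the imaginary part of the periods of a surface with the same vertical measured foliation as $X$, and this surface depends continuously on $b$.
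\end{prop}

If $b\in B\cap T$, the new surface lies in $\M$. In particular, if $v\in Z$ vanishes on the vertical saddle connections, then $\Rel_{isv}X$ is defined for all $s\in\R$ and has the same vertical foliation. The same holds in any other direction.

\begin{prop}[Mirzakhani--Wright \cite{MW}, Chen--Wright \cite{CW}]\label{boundary}
Let $\C$ be a vertical class with $F\neq\emptyset$, one of whose cylinders is crossed by a horizontal saddle connection contained in it. Let $\bar X$ be the possibly disconnected surface obtained by letting the widths of $\C$ tend to $0$. The subspace $T'\subset T$ annihilating the vanishing cycles is the tangent space at $\bar X$ of an affine invariant orbifold in a product of strata. Every $\nu\in T'$ with $\langle\nu,T'\rangle=0$ has zero absolute periods on $\bar X$.
\end{prop}

The last assertion is the nondegeneracy theorem of \cite{AEM} for disconnected surfaces. It reduces to the connected case because such an orbifold is a product of prime ones. In a prime one, the absolute periods of one component determine those of the others, and the ratios of areas are constant \cite{CW}.

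\begin{prop}[M\"oller \cite{Mol}, Eskin--Filip--Wright \cite{EFW}, Apisa--Wright \cite{AW}]\label{marked}
Suppose $k\geq2$ and let $X$ have dense orbit in $\M$. There is a translation cover $\varpi:X\to X_{\min}$ onto a primitive surface of genus at least two. This surface has at most one involution $J$ of derivative $-\mathrm{Id}$. Let $q,q'$ be regular points of $X$ outside a certain finite set, with $\varpi(q')\notin\{\varpi(q),J\varpi(q)\}$. Then the orbit of $(X,q,q')$ is dense in the space of surfaces of $\M$ with two marked points.
\end{prop}

\section{Splitting rel along cylinders}\label{splitting}

From here until the end of Section \ref{interfaces}, we assume that the leaves of $\FM$ are closed.

\subsection{Twist tori}

For a class $\C$ on a vertically stable surface and $v\in Z$, put
\[
\pi_\C v=\sum_{P\in\C}v(P)P^* .
\]
If the surface is vertically periodic, then $v=\sum_\C\pi_\C v$. The next proposition rests on the argument with twist tori from \cite{Ygo}.

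\begin{prop}\label{split}
For every $v\in Z$ we have $\pi_\C v\in Z$.
\end{prop}

\begin{proof}
Perturb $\Re\omega$ in the rational subspace of $T$ that annihilates the vertical saddle connections. This subspace contains $Z$. So we can make $p(\Re\omega)$ rational and keep the surface stable, by a generic choice in the direction of $Z$. The surface becomes vertically periodic, and $\C$ is unchanged by Lemma \ref{near}.

Write $c_P=r_Pc_\C$ for $P\in\C$, where $c_\C=\Im\omega(\gamma_\C)$ and $r_P\in\Q$. The forms $\gamma_\C$ of the different classes are pairwise non-proportional. After perturbing $\Im\omega$ in $T$, the numbers $1/c_\C$ are therefore linearly independent over $\Q$.

We may assume that $v$ is rational. The flow $\Rel_{isv}$ acts on the torus of twist parameters as the linear flow in the direction $(v(P)/c_P)_P$. By Kronecker's theorem, the orbit closure is a subtorus tangent to every $\pi_\C v$. This subtorus lies in the leaf, which is closed. The leaf is a countable union of plaques, so by Baire's theorem the subtorus is tangent to $Z$.
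\end{proof}

Thus $\pi_\C$ is a projection of $Z$, and we call its image $Z_\C$. Its kernel consists of the $v$ for which all cylinders of $\C$ are static. Since $\pi_\C v\in\ker p$, we have
\begin{equation}\label{area}
\sum_{P\in\C}v(P)c_P=0 .
\end{equation}
In other words, rel deformations preserve the area of each class.

\subsection{Walls}

A vertically periodic surface $X$ lies on a \emph{wall} if the restrictions to $Z$ of its vertical saddle connections span a line $\R\lambda\subset Z^*$. For small $w\in Z$ with $\pm\lambda(w)>0$, the surface $\Rel_wX$ is periodic and stable. Its cylinder diagram depends only on the sign, and we denote it by $X^\pm$. Its cylinders are those of $X$, together with at least one \emph{thin} cylinder, whose width is a positive multiple of $|\lambda(w)|$.

The width of a cylinder of $X$ is a concave function of $w$. It is affine unless one of its boundary circles contains inequivalent zeros. In that case we say that the cylinder is \emph{touched}. The projections $\pi_\C^+$ and $\pi_\C^-$ on the two sides agree on $\ker\lambda$.

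In the leaf of a rational surface, instability occurs only along a locally finite arrangement of hyperplanes of $Z$. Hence a generic line in any given direction meets only stable surfaces and walls. We always choose our paths in this way.

\begin{lem}\label{wall}
Let $X$ lie on a wall.
\begin{enumerate}
\item The thin cylinders of $X^\pm$ belong to a single class $\D_\pm$. The form $\lambda\circ\pi^\pm_\C$ equals $\lambda$ if $\C=\D_\pm$, and is zero otherwise.
\item A class contains a touched cylinder if and only if it is $\D_-$ or $\D_+$. The other classes satisfy $\pi_\C^+=\pi_\C^-$. If $\D_-=\D_+$, all classes do.
\item If $\D_-\neq\D_+$, there is an \emph{exit vector} $e\in Z^-_{\D_-}\cap Z^+_{\D_+}$ with $\lambda(e)=1$. Moreover $Z^-_{\D_-}=\R e\oplus Z^+_{\D_-}$.
\end{enumerate}
\end{lem}

\begin{proof}
For a thin cylinder $P$, the form $v\mapsto v(P)$ is a nonzero multiple of $\lambda$. Also $(\pi_\C v)(P)$ equals $v(P)$ if $P\in\C$, and $0$ otherwise. This proves (1).

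The area of a class is constant by \eqref{area}. The cylinders of $X$ contribute a concave function of $w$, which is affine exactly when none of them is touched. The thin cylinders contribute a convex function, which is affine exactly when there are none. This proves (2), the last assertion following from $\sum\pi_\C=\mathrm{Id}$.

For (3), write $\pi^-_{\D_-}=\pi^+_{\D_-}+\lambda(\cdot)e$. By (1), $\lambda(e)=1$. As both maps are projections, $\pi^+_{\D_-}e=0$ and $\pi^-_{\D_-}e=e$, which gives the direct sum. By (2), $\pi^+_\C e=\pi^-_\C e=0$ for $\C\neq\D_\pm$. Hence $\pi^+_{\D_+}e=e$.
\end{proof}

We will often use the following observation. Let $\lambda(e)>0$, and let $P$ be a cylinder of $X$ that is static for $e$ on one side of the wall, with speed $a$. A boundary of $P$ on that side is formed by the zeros that move furthest into $P$. So for any zeros $z_l$ and $z_r$ on the left and right boundaries of $P$ in $X$,
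\begin{equation}\label{ineq}
\begin{aligned}
e(z_l)\le a\le e(z_r)&\quad\text{if $P$ is static on $X^+$,}\\
e(z_r)\le a\le e(z_l)&\quad\text{if $P$ is static on $X^-$.}
\end{aligned}
\end{equation}

\section{Shrinking a class}\label{shrinking}

Let $\Ann(X)\subset V$ be the rational subspace of classes that vanish on all closed curves of $F(X)$. It contains $p\sigma_\C$. The next lemma uses a cylinder collapse that lowers the rank, a technique from \cite{MW,AW2}.

\begin{lem}\label{nu}
If $X$ is vertically stable and $F\neq\emptyset$, there is a rational $\nu\in T$ with $p\nu\in\Ann(X)$ and $\nu(\gamma_\C)\neq0$.
\end{lem}

\begin{proof}
Let $T_\C$ be the space of elements of $T$ that are combinations of the $P^*$ with $P\in\C$. For $\xi\in T_\C$, the form $\langle\xi,\cdot\rangle$ on $T$ is a multiple of $\gamma_\C$. Hence $T_\C=\R\sigma_\C\oplus Z_\C$.

Choose saddle connections $\beta_j$, each crossing one cylinder of $\C$, that form a basis of the dual of $T_\C$. Let $T'\subset T$ be their annihilator. Then $T=T'\oplus T_\C$ and $T'\cap Z=\ker\pi_\C$. Therefore $V=p(T')\oplus\R\,p\sigma_\C$. Since $p(T')$ has odd dimension, there is a rational $\nu\in T'$ with $p\nu\neq0$ and $\langle\nu,T'\rangle=0$. By nondegeneracy $\langle\nu,\sigma_\C\rangle\neq0$, that is, $\nu(\gamma_\C)\neq0$.

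Twist the cylinders of $\C$ so that $\Im\omega\in T'$. Then perturb $\Im\omega$ so that it lies in no proper rational subspace of $T'$. The $\beta_j$ are now horizontal. Collapse $\C$. The vanishing cycles include the $\beta_j$. They are annihilated by $\Im\omega$, hence by $T'$. So $T'$ is the space of Proposition \ref{boundary}, and $\nu$ has zero absolute periods on $\bar X$. Finally, $F$ embeds in $\bar X$.
\end{proof}

\begin{prop}\label{small}
Suppose that Theorem \ref{C} fails, and let $\varepsilon>0$. Then there is a rational surface $X\in\M$ on a wall, with $\C=\D_-\neq\D_+$ and exit vector $e$, such that:
\begin{enumerate}
\item on $X^-$, two vertical cylinders outside $\C$ have different speeds for $e$;
\item $\Im\omega$ has integer periods on the closed curves of $F(X^+)$;
\item the circumferences of the cylinders of $\C$ add up to at most $\varepsilon$.
\end{enumerate}
\end{prop}

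\begin{proof}
Start from a counterexample $(X,\C,v)$.

\emph{Making $X$ generic.} Let $H=\{\xi\in T:\xi(\gamma_\C)=0\}$. Perturb $\Re\omega$ so that it lies in no proper rational subspace of $H$. Every vertical saddle connection is now proportional to $\gamma_\C$ on $T$, so $X$ is stable. The expression of $v$ as a combination of twists is unchanged. By Lemma \ref{near}, $F$ still has two components with different speeds.

We claim that $\dim\Ann(X)=2$. Let $\xi\in\Ann(X)$ be rational with $\xi(\gamma_\C)=0$. Then $\langle\xi,\sigma_\C\rangle=0$. Also $\langle\xi,\Re\omega-\sigma_\C\rangle=\int_F\xi\wedge dx=0$, because $\xi$ is exact on $F$ and $\partial F$ is vertical. So $\langle\xi,\Re\omega\rangle=0$. By genericity $\langle\xi,H\rangle=0$, and $\xi$ is a multiple of $p\sigma_\C$. The claim now follows from Lemma \ref{nu}.

\emph{Shrinking.} Take $\nu$ from Lemma \ref{nu} with $\nu(\gamma_\C)=1$, and write $\Im\omega=\eta_0+c_0\nu$ with $\eta_0\in H$. The class $\nu$ vanishes on the asymptotic cycles carried by $F$, so $\eta_0$ is positive on them. Let $\eta\in H$ be an integral class whose direction is close to that of $\eta_0$. For every $c>0$, the class $\eta+c\nu$ lies in the cone of Proposition \ref{MiW}. Replace $\Im\omega$ by it, with $c$ small and rational. Then perturb $\Re\omega$ in $H$ to make $X$ rational and stable. By Lemma \ref{near}, neither $\C$ nor the topology of $F$ changes. We still have a counterexample, and $\Im\omega$ is integral on $F$.

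Let $\sigma_0$ be a primitive integral class proportional to $p\sigma_\C$. On any surface of the leaf, integrating the form that represents $\sigma_\C$ gives a map to a circle. A generic fibre is a union of closed leaves in $\C$, of total length
\[
|\langle\sigma_0,\Im\omega\rangle|=c\,|\langle\sigma_0,\nu\rangle| .
\]
Each cylinder of $\C$ contains a component of some generic fibre, and the number of cylinders is bounded. So (3) holds throughout the leaf if $c$ is small.

\emph{Reaching a wall.} Consider the stable surfaces of this leaf on which $\Ann$ is the same plane and Theorem \ref{C} fails for $\C$. Choose one with $\dim Z_\C$ minimal. Let $v\in Z_\C$ have different speeds on two cylinders $Q,Q'$ outside $\C$.

Choose a non-vertical direction $\theta$ without saddle connections. The flow in this direction is minimal, so it contains a segment from $Q$ to $Q'$. The path $\Rel_{se^{i\theta}v}X$ is defined for all $s$, and the zeros move parallel to the segment. As long as the cylinders outside $\C$ are untouched, they move rigidly. The length of the segment then changes at a constant nonzero rate, and we move in the direction that decreases it. It cannot reach $0$, so some cylinder outside $\C$ is eventually touched.

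Stop at the first wall where this happens, and call $X^-$ the side we come from. By Lemma \ref{wall}, we have $v\in Z_\C$ and $\D_-=\C$ at every wall up to this one, and here $\D_+\neq\C$. The set $F$ has not changed so far.

Closed curves of $F(X^-)$ survive in $F(X^+)$, so $\Ann(X^+)\subset\Ann(X^-)$. These spaces are equal by Lemma \ref{nu}, which gives (2). Write $v=\lambda(v)e+v_0$ with $v_0\in Z_\C^+\subset\ker\lambda$. By minimality, $v_0$ has the same speed on $Q$ and $Q'$. This gives (1).
\end{proof}

\section{Rigidity of the complement}\label{rigidity}

We prove Theorem \ref{C} by contradiction, starting from the surface of Proposition \ref{small}.

Let $N$ be the total cone angle divided by $\pi$. The projections $\pi_\C$ are determined by the labelled cylinder diagram. So exit vectors span only finitely many lines of $Z$. Rescale $e$ by a positive factor so that the smallest nonzero difference between two of its speeds is $1$. The largest is then at most a constant $K$ that depends only on $\M$. We take $\varepsilon<1/(100N^4K)$.

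\subsection{A well placed horizontal path}

Put $Z_0=\ker\pi^+_\C$ and $Z_1=Z_0\cap\ker\lambda$, so that $Z_0=\R e\oplus Z_1$. A surface is \emph{admissible} if it is reached from $X^+$ by a path tangent to $Z_0\otimes\mathbb C$ along which no cylinder of $\C$ is touched. By Lemma \ref{wall}, the class $\C$, the projection $\pi_\C$ and the topology of $F$ are constant along such a path. The cylinders of $\C$ are static for $Z_0$.

On a horizontally stable surface, let $\cR$ be the set of horizontal cylinders that meet a cylinder of $\C$. These are the cylinders whose core curves pair nontrivially with $\sigma_\C$, so $\cR$ is a union of horizontal classes. Let $\pi_\cR$ be the sum of their projections and $Z_\cR$ its image. The other horizontal cylinders are disjoint from $\C$. Hence
\begin{equation}\label{nested}
Z_\C\subset Z_\cR,\qquad \pi_\cR(Z_0)\subset Z_0 .
\end{equation}

A \emph{corner} is a point of the metric completion of $F$ that lies over a zero. There are at most $N$ corners. By Proposition \ref{small}(2), integrating $\Im\omega$ defines a \emph{level} in $\R/\Z$ on each component of $F$, up to a constant. Two corners of the same component are \emph{close} if their levels differ by at most $2\varepsilon$. Real rel deformations preserve differences of levels. The deformation $\Rel_{iu}$ changes them by the differences of the speeds of $u$.

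\begin{lem}\label{level}
Let $u\in Z_0$. On a horizontally stable admissible surface, suppose that close corners always have the same speed for $u$. Then $\pi_\cR u=0$.
\end{lem}

\begin{proof}
Let $P\in\cR$, and consider two cylinders of $\C$ that are met consecutively by a leaf of $P$. Either they share a saddle connection, or the leaf joins two edges of $\partial F$ inside $F$. These edges have length at most $\varepsilon$, so their endpoints are close. In both cases the two cylinders have the same speed.

A zero on the boundary of $P$ either lies on the boundary of one of these cylinders, or is joined to one along that side of $P$, inside $F$. So it also has this speed. Thus $P$ is static.
\end{proof}

\begin{prop}\label{path}
There are $W>0$ and horizontally stable surfaces $Y_x=\Rel_{xe}Y_0$, admissible for $0<x<W$, with the following properties.
\begin{enumerate}
\item We have $e\in Z_\cR$, and two horizontal cylinders outside $\cR$ have different speeds for $e$.
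\item The surfaces $Y_0$ and $Y_W$ lie on vertical walls, and $e\in Z_\C$ for $x$ slightly less than $0$ or slightly greater than $W$.
\item Let $0<x<W$ with $Y_x$ vertically stable. The path $\Rel_{-i\tau e}Y_x$, $\tau>0$, meets a first horizontal wall, and just beyond it every cylinder of $\cR$ is static for $e$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The starting point.} Deformations by $iZ_1$ preserve the vertical foliation of the wall surface $X$. Consider the pairs of corners, in a common component of $F$, whose speeds differ for some element of $Z_1$. There are at most $N^2$ such pairs. So we can move in $iZ_1$ until the levels in each pair differ by more than $1/(4N^2)$. We then perturb slightly along the wall, so that the surface is horizontally stable and in general position.

From now on we move only in the complex direction $e$, and write $\tau$ for the imaginary displacement. Real deformations do not change the horizontal cylinders. As $e\in Z_\C^-$, the first inclusion in \eqref{nested} gives $e\in Z_\cR$ on both sides of the wall.

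A point of $F$ inside a cylinder of $\cR$ has the same level as a point of $\partial F$. These levels form a set of measure at most $2\varepsilon<1$. A closed vertical leaf of $F$ runs through all levels, so it meets a horizontal cylinder outside $\cR$. On $X^-$, the vertical cylinder containing this leaf has the same speed as that horizontal cylinder. So Proposition \ref{small}(1) shows that property (1) holds at the start.

\emph{The range of $\tau$.} By Lemma \ref{level}, as long as $e\in Z_\cR$ there are two close corners with different speeds for $e$. Each pair is close during at most one interval of $|\tau|\leq1/(4K)$, of length at most $4\varepsilon$. So $|\tau|\leq4N^2\varepsilon$ as long as $e\in Z_\cR$.

In this range, and slightly beyond it, differences of levels change by less than $1/(8N^2)$. So the pairs separated above are never close. By Lemma \ref{level}, $\pi_\cR Z_1=0$. Consequently
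\begin{equation}\label{line}
Z_0\cap Z_\cR=\R e\quad\text{whenever }e\in Z_\cR .
\end{equation}

\emph{Crossing a horizontal wall.} Suppose that we reach a horizontal wall, with form $\lambda'$, from a side where $e\in Z_\cR$. The thin cylinders on this side belong to $\cR$. So $\lambda'(Z_1)=0$ and $\lambda'(e)\neq0$.

If the thin cylinders on the far side also belong to $\cR$, the cylinders outside $\cR$ are untouched, and property (1) persists. Otherwise, on the far side, $u=\pi_\cR e$ satisfies $\lambda'(u)=0$ by Lemma \ref{wall}(1). By \eqref{nested} we have $u\in Z_0$, hence $u\in Z_1$ and $u=\pi_\cR u=0$.

\emph{The descent.} Take an admissible surface satisfying (1), and move along $\R e$ in both directions until a cylinder of $\C$ is touched. This happens in finite time. Indeed, some cylinder of $\cR$ is not static, and a zero on its boundary moves relative to a cylinder of $\C$ that crosses it. We obtain a family $Y_x$ with $0\leq x\leq W$.

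From each vertically stable $Y_x$, decrease $\tau$. By \eqref{area} some horizontal cylinder shrinks, so we meet a wall, at a value of $\tau$ independent of $x$. If property (1) persists across the wall for some $x$, we cross there and repeat. The values of $\tau$ at walls form a discrete set, and $\tau$ stays bounded. So the process stops, and then (3) holds.

It remains to prove (2). Consider either end of the family, a vertical wall with form $\lambda''$, where $\lambda''(e)\neq0$. The class $\C$ is touched there. It has no thin cylinder on the inner side, where it is static. So the thin cylinders on the outer side belong to $\C$.

Let $u=\pi_\C e$, computed on the outer side. Then $\lambda''(e-u)=0$. The two projections agree on $\ker\lambda''$, so $e-u\in Z_0$. Also $e-u\in Z_\cR$ by \eqref{nested}. Now \eqref{line} and $\lambda''(e)\neq0$ give $e=u$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

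We show that the family of Proposition \ref{path} cannot exist. All speeds now refer to $e$.

We give each vertical cylinder of $Y_0$ and $Y_W$ a \emph{label}. For a cylinder of $\C$, it is the speed for $0<x<W$. The other cylinders, which we call $F$-cylinders, are static on the outer side of the wall, and their label is their speed there. By \eqref{ineq}, on $Y_0$ the speeds of the boundary zeros satisfy
\begin{equation}\label{labels}
\begin{aligned}
\text{left}\le\text{label}\le\text{right}&\quad\text{for a cylinder of $\C$,}\\
\text{right}\le\text{label}\le\text{left}&\quad\text{for an $F$-cylinder.}
\end{aligned}
\end{equation}
On $Y_W$ all these inequalities are reversed.

An $F$-cylinder that meets a horizontal cylinder outside $\cR$ has the speed of that cylinder as its label. By Proposition \ref{path}(1), the labels on $Y_0$ are therefore not all equal. We call the vertical saddle connections \emph{edges}. We will show that every edge of $Y_0$ has the same label on both sides. As $Y_0$ is connected, this is a contradiction.

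Call a cylinder of $\cR$ \emph{thin} if its height vanishes at the wall of Proposition \ref{path}(3), and \emph{thick} otherwise. The top of a thin cylinder is faster than its bottom. An edge is \emph{short} if it crosses only thin cylinders, and \emph{long} otherwise.

\medskip\noindent\textbf{Step 1: thick cylinders.}
\emph{All cylinders of $\C$ crossing a thick cylinder $P$ have the same label $a(P)$. Suppose that an edge of $Y_0$ or $Y_W$ leaves $P$ upwards and crosses only thin cylinders before ending at a zero $z$. Then $e(z)\leq a(P)$. If it leaves $P$ downwards, then $e(z)\geq a(P)$.}

Beyond the horizontal wall all cylinders of $\cR$ are static, and they cover $\C$. So the cylinders of $\C$ crossing $P$ all have the speed that $P$ has there. Call it $a(P)$. By the horizontal version of \eqref{ineq}, on the wall every zero on the top of $P$ has speed at most $a(P)$, and every zero on its bottom has speed at least $a(P)$.

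The vertical segment from $P$ to $z$ persists on $Y_x$ for $x$ near the end of the interval. Choose such an $x$ with $Y_x$ vertically stable. The segment also persists as we descend from $Y_x$ to the wall, where its thin part vanishes. So $z$ lies on the top, or on the bottom, of $P$ at the wall. The inequalities follow.

\medskip\noindent\textbf{Step 2: long edges.}
\emph{On $Y_0$ and on $Y_W$, every long edge has the same label on both sides.}

This is clear if the edge crosses a horizontal cylinder outside $\cR$. Otherwise it crosses a thick cylinder $P$. Put $a=a(P)$ and follow a leaf of $P$ on $Y_0$ from left to right. The cylinders of $\C$ that it meets have label $a$. Between two consecutive ones, let it cross $F$-cylinders with labels $b_1,\dots,b_m$. By \eqref{labels}, $b_1\geq\dots\geq b_m$.

Follow the edge on the left of the first $F$-cylinder upwards to its endpoint $z$. This edge borders a cylinder of $\C$ with label $a$. So it stays in $\cR$, and the last thick cylinder $P'$ that it crosses has $a(P')=a$. By \eqref{labels} and Step 1, $b_1\leq e(z)\leq a$. Following the edge on the right of the last $F$-cylinder downwards gives $b_m\geq a$. Hence all the $b_j$ equal $a$.

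On $Y_W$ the argument is the same, with left and right exchanged.

\medskip\noindent\textbf{Step 3: a length estimate.}
Let $E$ be a short edge of $Y_0$, with lower endpoint $z^-$ and upper endpoint $z^+$, of speeds $s^-<s^+$.

\emph{Suppose that $E$ has an $F$-cylinder of label $b$ on its right. Then $E$ is the left side of a rectangle that ends on a cylinder of $\C$ with label $b$, and the length of this rectangle is at least $(s^+-b)W$.}

By \eqref{labels}, $b\leq s^-$. Sweep $E$ horizontally to the right. A zero met by the interior of this band would lie between two of the thin cylinders crossed by $E$, so its speed would exceed $s^-$. But the zeros on the right of an $F$-cylinder with label $b$ have speed at most $b$. So the band passes through the interior of a single edge.

The upper endpoint of that edge has speed at most $b$, so the edge is long. By Step 2 the next cylinder has label $b$. We continue in this way until the band reaches $\C$, which it does because thin cylinders belong to $\cR$.

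As $x$ increases, $z^+$ moves along the top of the rectangle towards that cylinder of $\C$, at relative speed $s^+-b$. It does not touch the cylinder before time $W$. This proves the estimate.

Symmetrically, suppose that $E$ has an $F$-cylinder of label $b$ on its left. Then the band to the left ends on a cylinder of $\C$ with label $b$, after a length of at least $(b-s^-)W$.

\medskip\noindent\textbf{Step 4: short edges.}
Let $S$ be a thin cylinder. Choose a number $y$ strictly between its bottom and top speeds and different from all labels. Call a label \emph{low} if it is less than $y$, and \emph{high} otherwise. A short edge crossing $S$ has one endpoint slower than $y$ and one faster. By \eqref{labels}, the labels on its left and right are as follows.
\[
\begin{array}{c|cccc}
 & \C\,|\,\C & \C\,|\,F & F\,|\,\C & F\,|\,F\\ \hline
Y_0 & \text{low, high} & \text{low, low} & \text{high, high} & \text{high, low}\\
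Y_W & \text{high, low} & \text{high, high} & \text{low, low} & \text{low, high}
\end{array}
\]
A \emph{gap} is a segment of the core curve of $S$ between consecutive crossings of $\C$. If its left and right ends have labels $a$ and $a'$, its length on $Y_x$ is
\[
\ell(x)=\ell(0)+(a'-a)x .
\]

\emph{No short edge of $Y_0$ has type $F|F$.} Suppose that such an edge crosses $S$. By Step 3, the gap containing it has end labels $a\geq s^+$ and $a'\leq s^-$, and
\[
\ell(0)\geq(a-s^-)W+(s^+-a')W>(a-a')W .
\]
So $\ell(W)>0$. On $Y_W$ this gap leads from a high label to a low one through $F$-cylinders. This contradicts the table and Step 2. By symmetry, no short edge of $Y_W$ has type $F|F$ either.

Going around the core curve of $S$ on $Y_0$, we thus never pass from high to low. As the curve is closed, its labels are all low or all high. The same holds on $Y_W$. The two surfaces are in the same case, since the cylinders of $\C$ keep their labels. The half-turn $(Y_x,e)\mapsto(-Y_x,-e)$ exchanges the two cases, so assume that the labels are low. The short edges crossing $S$ on $Y_0$ then have type $\C|F$.

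\emph{If a short edge $E$ of $Y_0$ has type $\C|F$, with labels $a$ and $b$, then $a\geq b$.} We have $a,b\leq s^-$. Let $S'$ be the lowest thin cylinder crossed by $E$. By the table, the labels along $S'$ are low for the threshold attached to $S'$. By Step 3, the gap of $S'$ that starts at $E$ ends on a label $b$, and $\ell(0)\geq(s^+-b)W$.

On $Y_W$, the short edges crossing $S'$ have type $F|\C$. So by Step 2 all the $F$-cylinders in this gap have label $a$. The zero $z^-$ lies on the bottom of $S'$. On $Y_W$ it is at distance $(s^--a)W$ from the left end of the gap, and at distance
\[
\ell(0)-(s^--b)W\geq(s^+-s^-)W>0
\]
from the right end. If $s^->a$, then $z^-$ is an endpoint of an edge between two $F$-cylinders with label $a$. The inequalities \eqref{labels} for $Y_W$ then force $s^-=a$, a contradiction. Hence $a=s^-\geq b$.

So the labels never increase along the core curve of $S$ on $Y_0$. Since this curve is closed, they are constant. Every short edge of $Y_0$ therefore has the same label on both sides. With Step 2, this proves Theorem \ref{C}. \qed

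\section{Closed leaves and covers}\label{covers}

\subsection{Interfaces}\label{interfaces}

Consider a vertically periodic and stable surface with at least two vertical classes. An \emph{interface zero} is a zero that lies on the boundaries of cylinders from two different classes. Such zeros exist because the surface is connected.

\begin{prop}\label{interface}
All interface zeros are equivalent. Their equivalence class does not change across a wall.
\end{prop}

\begin{proof}
For each class $\C$, an interface zero lies on the boundary of a cylinder outside $\C$. By Theorem \ref{C}, each $\pi_\C v$ takes the same value on all interface zeros. Hence so does $v=\sum\pi_\C v$.

Let $z_-$ and $z_+$ be interface zeros on the two sides of a wall with form $\lambda$. Let $w\in\ker\lambda$. Each $\pi_\C w$ lies in $\ker\lambda$ and is the same on both sides. Its values at $z_-$ and $z_+$ both equal its speed on any cylinder of the wall surface outside $\C$. Thus $w(z_-)=w(z_+)$.

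It remains to treat one vector $e$ with $\lambda(e)=1$. If $\D_-=\D_+$, take $e\in Z_{\D_-}$. Otherwise take the exit vector. In both cases $a_\pm=e(z_\pm)$ is the speed on $X^\pm$ of every cylinder outside $\D_\pm$. If some class differs from both $\D_-$ and $\D_+$, it is untouched, and $a_-=a_+$.

So suppose that $\D_-\neq\D_+$ are the only classes and that $a_-\neq a_+$. Choose $y$ strictly between $a_-$ and $a_+$ and different from all speeds. By connectedness, some cylinder of $X^-$ has its two boundary speeds on opposite sides of $y$. It belongs to $\D_-$, so it either vanishes at the wall or is static on $X^+$. In both cases, the wall surface has a vertical saddle connection whose endpoints have speeds on opposite sides of $y$.

Apply \eqref{ineq} to the cylinder on its left. If that cylinder is in $\D_-$ we get $a_+<y$, and if it is in $\D_+$ we get $a_->y$. Either way $a_+<a_-$. The cylinder on its right gives $a_+>a_-$, a contradiction.
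\end{proof}

\begin{prop}\label{regular}
Suppose $k\geq2$. There is a zero $z_0$ with the following property. If $X$ has dense orbit in $\M$, then $\varpi:X\to X_{\min}$ sends every zero not equivalent to $z_0$ to a regular point.
\end{prop}

\begin{proof}
Take a surface $Y\in\M$ with a vertical class $\C$, and make $\Re\omega$ generic among the elements of $T$ that vanish on $\gamma_\C$. All vertical saddle connections are then proportional to $\gamma_\C$ on $T$. Since $k\geq2$, the class $p(\Re\omega)$ is not a multiple of $p\sigma_\C$, so $F\neq\emptyset$. Let $z_0$ be a zero on $\partial F$.

By Lemma \ref{near}, the decomposition into $\C$ and $F$ persists on nearby surfaces, after rotating them to make $\C$ vertical. So the triples $(Y',q,q')$, with $Y'$ near $Y$, $q$ inside a cylinder of $\C$ and $q'\in F$, form a nonempty open set $\mathcal O$.

Suppose that $z$ is not equivalent to $z_0$ and that $\varpi(z)$ is a zero. Choose two parallel segments of equal length leaving $z$, whose images in $X_{\min}$ are distinct. Let $q,q'$ be their endpoints. As their common holonomy varies, $\varpi(q')$ and $J\varpi(q)$ move in opposite directions. So for a generic choice Proposition \ref{marked} applies, and the orbit of $(X,q,q')$ meets $\mathcal O$.

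We obtain a surface with two parallel segments of equal length $\ell$ leaving $z$, one ending in $\C$ and the other in $F$. After a rotation and a small perturbation, this surface $X_0$ is rational, vertically stable and in general position, and $\C$ is vertical. Then $z_0$ is an interface zero. We may also assume that the direction $\theta$ of the segments is not vertical and contains no saddle connection, and that $\ell$ is generic.

Choose $v\in Z$ with $v(z_0)=0$ and $v(z)=1$. Follow the path $X_s=\Rel_{se^{i\theta}v}X_0$ for $0\leq s\leq\ell$, giving speed $0$ to $q$ and $q'$. These points remain the endpoints of two segments of length $\ell-s$ leaving $z$.

By Proposition \ref{interface}, all interface zeros along the path have speed $0$. Between walls, $q$ and $q'$ can only cross vertical saddle connections of nonzero speed, and these have the same class on both sides. At the walls, $q$ and $q'$ are inside cylinders because $\ell$ is generic. So $q$ stays in $\C$ and $q'$ stays outside $\C$.

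Both points tend to $z$ as $s\to\ell$, and $X_\ell$ is stable. Hence $z$ is an interface zero of $X_\ell$. This contradicts $v(z)=1$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

Assume (i). If $k=1$, then $\M$ consists of torus covers of a fixed degree, because it is arithmetic \cite{Wri1}. So (ii) holds.

Let $k\geq2$, let $X$ have dense orbit, and let $\N$ be the orbit closure of $X_{\min}$. The covers of surfaces of $\N$ of degree $\deg\varpi$ form a closed invariant set, which therefore contains $\M$. Near $X$, passing to the covered surface is a linear map from $T$ to the tangent space of $\N$. This map is onto. Indeed, $\M$ and $\N$ are algebraic \cite{Fil}, and the surfaces covered by those of $\M$ form a dense constructible subset of $\N$.

By Proposition \ref{regular}, all preimages of zeros of $X_{\min}$ are equivalent to $z_0$. A path between zeros of $X_{\min}$ lifts to a path between such preimages, so its period is constant along $Z$. Hence $Z$ lies in the kernel of the linear map, and $\dim\N\leq2k$. On the other hand, $V$ is pulled back from the absolute tangent space of $\N$, so $\N$ has rank at least $k$. Thus $\N$ has no rel.

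Conversely, assume (ii). Along a leaf, the covered surface has constant absolute periods. As $\N$ has no rel, it is a fixed surface $Y$. Let surfaces $X_n$ of this leaf converge to $X$. After passing to a subsequence, they lie on one branch of $\M$ and the maps $X_n\to Y$ converge. For large $n$, the surface $X_n$ then has the same absolute periods as $X$. So $X$ belongs to the leaf. \qed

\subsection{Proof of Theorem \ref{B}}

We use the following theorem of Chaika and Weiss \cite{ChW}. For $v\in Z$, either the flow $\Rel_{tv}$ is mixing on the unit area locus of $\M$, or there is a subspace $Z'\subset Z$ containing $v$ such that every leaf of the foliation tangent to $Z'\otimes\mathbb C$ is closed.

Such a subspace $Z'$ is rational. To see this, take a rational and vertically stable surface in $\M$. The map $u\mapsto(u(P)/c_P)_P$ is injective on $Z$ and defined over $\Q$. By Kronecker's theorem, as in Proposition \ref{split}, the image of $Z'$ contains the smallest rational subspace through each of its vectors. So this image is rational, and so is $Z'$.

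Suppose that $v$ lies in no proper rational subspace of $Z$ and that its flow is not mixing. Then $Z'=Z$, so the leaves of $\FM$ are closed, and $\M$ satisfies (ii) by Theorem \ref{A}. This proves the first assertion. A measurable union of leaves is invariant under $\Rel_{tv}$, which gives ergodicity. \qed

\end{document}
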